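\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\1}{\mathbf 1}
\newcommand{\ov}{\overline}
\newcommand{\un}{\underline}
\newcommand{\vep}{\varepsilon}
\newcommand{\cov}{\operatorname{cov}}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cI}{\mathcal I}

\begin{document}

\title[Large deviations of all orders for heavy-tailed time series]{A L\'evy--It\^o decomposition and large deviations of all orders for heavy-tailed time series}
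\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We couple the random walk generated by a rapidly mixing stationary sequence with the sum of a Brownian motion and an independent Poisson-type process of clusters. If a moment of order $p>2$ is finite, the error lies below the scale of the central limit theorem, and the coupling fails with a probability smaller than every power of the sample size. Regular variation, anti-clustering, vanishing small values and regeneration are not assumed. We deduce that precise large deviations hold if and only if they hold for very short samples. This gives time series versions of three classical results: Nagaev's formula on the whole axis with its sharp threshold, the ruin formula of Embrechts and Veraverbeke beyond regular variation, and sample path large deviations with any number of big jumps. Examples include multivariate stochastic recurrence equations, GARCH processes of any order and the lognormal stochastic volatility model.
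\end{abstract}

\maketitle

\section{Background and basic motivation}\label{sec:intro}

Three theorems describe the rare events of a random walk $S_n=X_1+\cdots+X_n$ with iid centered heavy-tailed steps. Suppose first that $X$ is regularly varying with index $\alpha>2$ and has variance $\sigma^2$. The formula of A.V. and S.V. Nagaev \cite{avn,svn} states that
\begin{equation}\label{eq:nagaev}
\P(S_n>x)\sim\ov\Phi\Big(\frac x{\sigma\sqrt n}\Big)+n\,\P(X>x)\quad\text{uniformly for }x\ge\sqrt n,
\end{equation}
where $\ov\Phi$ is the standard normal tail; see Rozovskii \cite{roz} for other tails. Second, Embrechts and Veraverbeke \cite{ev} proved for $\rho>0$ that
\begin{equation}\label{eq:ev}
\P\Big(\sup_{k\ge0}(S_k-\rho k)>x\Big)\sim\frac1\rho\int_x^\infty\P(X>y)\,dy
\end{equation}
whenever the integrated tail is subexponential. Third, in the regularly varying case, Rhee et al. \cite{rbz} found the asymptotic probability of a set of paths that cannot be reached with fewer than $k$ big jumps. It is of order $(n\P(|X|>n))^k$.

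The search for time series versions of these results goes back to Davis and Hsing \cite{dh}, Jakubowski \cite{jak} and Mikosch and Samorodnitsky \cite{ms}. Our starting point is the general theory of Mikosch and Wintenberger \cite{mw13,mw16}. They consider a regularly varying stationary sequence satisfying an anti-clustering condition and a vanishing-small-values condition. They show that the tails of the sum, of its running maximum and of the ruin functional are governed by one cluster of extremes, and they express the constants through the spectral tail process. Buritic\'a et al. \cite{bmw} extended this theory to blocks in sequence spaces, and Freitas et al. \cite{ffmt} adapted it to dynamical systems.

In this approach the small values are discarded, with an error $o(n\P(|X|>x))$. It therefore sees neither the Gaussian term in \eqref{eq:nagaev} nor a second cluster, and it is confined to regular variation. The results we know beyond these limits depend on a special structure. Peligrad et al. \cite{pszw} extended \eqref{eq:nagaev} to linear processes. Mikosch and Rodionov \cite{mr} treated subexponential tails under $m$-dependence. Chen et al. \cite{crz} obtained several big jumps for a scalar affine recursion with non-negative multipliers and a regeneration scheme. Even for this recursion, the regions covered in Buraczewski et al. \cite{bdmz} and in \cite{mw13} do not contain the transition between the two terms of \eqref{eq:nagaev}.

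We derive all three theorems from one structural result. Let $(X_t)$ be centered and geometrically mixing, with $\E|X|^p<\infty$ for some $p>2$. We construct a Brownian motion $W$ and an \emph{independent} process $(\xi_t)$, made of rare clusters of an explicit Poisson type, such that for some $\delta>0$ and all large $n$,
\begin{equation}\label{eq:informal}
\P\Big(\max_{k\le n}\Big|S_k-W_k-\sum_{t=1}^k\xi_t\Big|>n^{1/2-\delta}\Big)\le e^{-n^\delta}.
\end{equation}
Nothing else is assumed about the tails or about extremal dependence. Since the right-hand side is smaller than every power of $n$, the coupling remains valid on the rare events that we want to study.

The two classical kinds of approximation do not have this property. Strong invariance principles, such as that of Berkes et al. \cite{blw}, count the large values as errors. Compound Poisson approximations (Hsing et al. \cite{hhl}, Barbour et al. \cite{bcl}, Chenavier and Otto \cite{co}) describe the exceedances alone, and their error terms can exceed the probability of two or three large clusters. Our task is to separate the large values from the sum of the small ones, conditionally on an arbitrary rare configuration of clusters. Bernstein's blocks are of no direct help, because a cluster may fall into a discarded block. We cut the time series only at stretches that are free of large values, and show that conditioning on this event does not destroy the mixing. The argument combines inclusion--exclusion, as in cluster expansions (see Scott and Sokal \cite{ss}), with the duplication of variables familiar from statistical mechanics (see Ginibre \cite{gin}).

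Section~\ref{sec:prel} introduces the mixing condition and the cluster process. Section~\ref{sec:main} contains the decomposition, Theorem~\ref{thm:main}. In Section~\ref{sec:appl} we apply it to sums and suprema (Theorem~\ref{thm:local}), to the whole axis (Theorem~\ref{thm:axis}), to ruin (Theorem~\ref{thm:ruin}) and to several big jumps (Theorem~\ref{thm:multi}), and we check the conditions for standard models. The proofs are collected in Section~\ref{sec:proofs}.

\section{Preliminaries}\label{sec:prel}

Throughout, $(X_t)_{t\in\mathbb Z}$ is strictly stationary with values in $\R^d$, $S_0=0$, and $\ov F(x)=\P(|X|>x)$, where $X=X_0$. Intervals of time are sets of integers. The letter $C$ denotes constants that do not depend on $n$ or $x$.

\subsection{Mixing conditions}
For a stationary sequence $(Y_t)$, let $\beta_Y(m)$ be the total variation distance between the law of $((Y_t)_{t\le0},(Y_t)_{t\ge m})$ and the product of its two marginals.

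\smallskip\noindent
\emph{Condition} {\bf(M)}. There is a function $\vartheta$, with $\vartheta(m)=O(m^{-b})$ for every $b>0$, such that the following holds. For every $m$ there is a sequence $(Y_t)$, jointly stationary with $(X_t)$, such that $Y_0$ has the law of $X$ and
\[
\beta_Y(m)\le\vartheta(m),\qquad\P(|X_0-Y_0|>\vartheta(m))\le\vartheta(m).
\]
We write {\bf(M$_{\exp}$)} if $\vartheta(m)=O(e^{-m^\gamma})$ for some $\gamma>0$.

\smallskip
For a geometrically $\beta$-mixing sequence one takes $Y=X$. The approximation allows us to include recursions that are not mixing; see Example~\ref{ex:sre}.

Suppose that $\E|X|^p<\infty$ for some $p>2$. H\"older's inequality gives
\[
\|X_0-Y_0\|_2=O(\vartheta(m)^{1/2-1/p}),
\]
and Davydov's inequality then gives the same bound for $\cov(X_0,X_m)$. Hence
\begin{equation}\label{eq:cov}
\Sigma=\sum_{t\in\mathbb Z}\cov(X_0,X_t)\ \text{ converges, and }\ \cov(S_\ell)=\ell\,\Sigma+O(1).
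\end{equation}
For $d=1$ we write $\Sigma=\sigma^2$.

\subsection{The cluster process}\label{sec:cluster}
Assume {\bf(M)} and $\E|X|^p<\infty$ for some $p>0$, and fix $\eta\in(0,1)$. For large $n$ put
\[
u=n^{1/p+\eta},\quad\pi=\ov F(u)\le Cn^{-1-p\eta},\quad m=\lceil n^{\eta/4}\rceil,\quad D=\lfloor n^\eta\rfloor,\quad T=[-n,2n].
\]
Let $r$ be the largest integer with $r\le n^{\eta/8}$ and $\vartheta(m)\le n^{-10r}$, and let $R=40rm$. Then $r\to\infty$ and $r(R+m)\le D$. Under {\bf(M$_{\exp}$)}, $r$ grows at least like a power of $n$.

A quantity is called \emph{negligible} if it is $O(n^{-\kappa r})$ for some $\kappa>0$. It is then smaller than every power of $n$, and under {\bf(M$_{\exp}$)} it is $O(e^{-n^\delta})$ for some $\delta>0$.

Let $(Y_t)$ be the sequence given by {\bf(M)} for this $m$, and put $\un Y_t=Y_t\1_{|Y_t|>u}$. An \emph{exceedance} is a time $t$ with $|Y_t|>u$. We write $E(I)$ for the event that the set $I$ contains no exceedance. For an interval $I$ we write $I^+$ for its $R$-neighborhood.

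A \emph{cluster} is a word $c=(c_1,\ldots,c_\ell)$ of length $\ell\le D$ with three properties: each entry is zero or has norm larger than $u$, the first and last entries are non-zero, and there are no $R$ consecutive zeros. On the clusters of length $\ell$ we define the measure
\begin{equation}\label{eq:Pi}
\Pi(dc)=\frac{\P\big((\un Y_t)_{t\in I}\in dc,\ E(I^+\setminus I)\big)}{\P(E(I^+))},\qquad I=[1,\ell].
\end{equation}
The denominators are at least $1/2$, and the events in the numerators are disjoint for different $\ell$. Hence $\Pi$ has total mass at most $2\pi$, and, with $\|c\|_1=\sum_i|c_i|$,
\begin{equation}\label{eq:crude}
\Pi\{\|c\|_1>y\}\le2D\,\ov F(y/D).
\end{equation}

A cluster of length $\ell$ placed at time $t$ occupies $[t,t+\ell-1]$. A family of intervals in $T$ is \emph{admissible} if it has at most $r$ members, each of length at most $D$, with at least $R$ times between any two of them.

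Take a Poisson process of pairs $(t,c)$, $t\in T$, whose intensity is counting measure times $\Pi$, and condition it on occupying an admissible family. The \emph{cluster process} $\xi=(\xi_t)_{t\in T}$ consists of these clusters and is zero elsewhere. An admissible configuration $(t_i,c^{(i)})_{i\le k}$ thus has probability
\begin{equation}\label{eq:gibbs}
\cZ^{-1}\prod_{i=1}^k\Pi(dc^{(i)}),\qquad\text{where }1\le\cZ\le e^{8n\pi}=1+O(n^{-p\eta}).
\end{equation}
Subfamilies of admissible families are admissible. Therefore the probability that $\xi$ \emph{contains} these $k$ clusters is at most $\prod_i\Pi(dc^{(i)})$.

\subsection{Heavy tails}
Let $\cH$ be the class of positive non-increasing functions $H$, tending to zero, such that for every $\vep\in(0,1)$,
\begin{itemize}
\item[(H1)] $H(x-x^{1-\vep})\sim H(x)$ as $x\to\infty$;
\item[(H2)] there is $\theta>0$ with $H(x^{1-\theta})\le H(x)^{1-\vep}$ for large $x$.
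\end{itemize}
This class contains the regularly varying tails of negative index and the lognormal tails. By monotonicity, (H1) gives $H(x')\sim H(x)$ uniformly for $|x'-x|\le x^{1-\vep}$. Iterating (H2) gives $H(x)\ge\exp(-(\log x)^C)$ for large $x$.

Following Basrak and Segers \cite{bs}, the sequence $(X_t)$ is \emph{regularly varying} with index $\alpha>0$ and \emph{spectral tail process} $\Theta$ if the finite-dimensional distributions of $(X_t/x)$, given $|X_0|>x$, converge to those of $(P_\alpha\Theta_t)$. Here $|\Theta_0|=1$, and $P_\alpha$ is a Pareto$(\alpha)$ variable independent of $\Theta$. For Karamata's theorem and Potter's bounds we refer to \cite{bgt}.

\section{A coupling approach to large deviations}\label{sec:main}

The following theorem is the basis of all our results.

\begin{theorem}\label{thm:main}
Let $(X_t)$ be a strictly stationary $\R^d$-valued sequence such that
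\begin{enumerate}
\item[\rm1.] condition {\bf(M)} holds,
\item[\rm2.] $\E|X|^p<\infty$ for some $p>0$, and $\E X=0$ if $p>1$.
\end{enumerate}
Fix $\eta\in(0,1)$, with $\eta<(p-2)/(24p)$ if $p>2$. For every large $n$ one can construct on one probability space the vector $(X_1,\ldots,X_n)$, the cluster process $\xi$, and a process $W$ independent of $\xi$, such that outside an event of negligible probability
\begin{equation}\label{eq:main}
\max_{1\le k\le n}\Big|S_k-W_k-\sum_{t=1}^k\xi_t\Big|\le h,\qquad\max_{1\le t\le n}|X_t-\xi_t|\le u+1.
\end{equation}
If $p>2$, then $W$ is a Brownian motion with covariance $\Sigma$, and $h=n^{1/2-\eta/2}$. If $p\le2$, then $W=0$ and $h=n^{1/p+3\eta}$.
\end{theorem}

We prove it in Sections~\ref{sec:swap} and \ref{sec:pfmain}. Since $W$ is independent of $\xi$, its Gaussian law absorbs the error $h$. This gives the tail of $S_n$ with relative error, whatever the shape of the tail of $X$.

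\begin{corollary}\label{cor:free}
Assume in addition that $d=1$, $p>2$ and $\sigma^2>0$. Then, uniformly for $x\in\R$,
\[
\P(S_n>x)=\big(1+O(n^{-\eta/4})\big)\,\E\,\ov\Phi\Big(\frac{x-\xi_1-\cdots-\xi_n}{\sigma\sqrt n}\Big)+\text{\rm a negligible term}.
\]
\end{corollary}

\begin{proof}
Let $v=h/(\sigma\sqrt n)=n^{-\eta/2}/\sigma$. For $z\le n^{\eta/4}$ we have $\ov\Phi(z\pm v)=(1+O(n^{-\eta/4}))\ov\Phi(z)$. For $z>n^{\eta/4}$ both $\ov\Phi(z)$ and $\ov\Phi(z\pm v)$ are negligible. Now use \eqref{eq:main} and condition on $\xi$.
\end{proof}

\begin{remark}
The theorem has limits. For $p\le2$ the error $h$ exceeds the scale of the stable limit theorem by a small power of $n$, so it is informative only about large deviations. The exponent $\delta$ in \eqref{eq:informal} is small, and we do not treat Weibull tails. The abstract large deviation theorems of \cite{mw16} need no mixing condition, so they are not contained in ours.
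\end{remark}

\section{Applications}\label{sec:appl}

\subsection{Large deviations for sums and suprema}
Let $d=1$ and $M_n=\max_{0\le k\le n}S_k$. We write $g_n$ for either $S_n$ or $M_n$, and we fix $H\in\cH$.

\smallskip\noindent
\emph{Condition} {\bf(L$_g$)}. There is $K_0$ such that for every $K>K_0$,
\[
\sup_{L^{K_0}\le x\le L^K}\Big|\frac{\P(g_L>x)}{L\,H(x)}-1\Big|\to0,\qquad L\to\infty.
\]

The exponent $K_0$ may be arbitrarily large. The condition therefore concerns samples that are very short compared with the level $x$, and in which ordinary values play no role.

\begin{theorem}\label{thm:local}
Let $(X_t)$ be a real-valued strictly stationary sequence such that
\begin{enumerate}
\item[\rm1.] $\E|X|^p<\infty$ for some $p>0$, and $\E X=0$ if $p>1$,
\item[\rm2.] either {\bf(M$_{\exp}$)} holds, or {\bf(M)} holds and $H$ is regularly varying.
\end{enumerate}
Then {\bf(L$_g$)} holds if and only if, for all $\vep>0$ and $K<\infty$,
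\begin{equation}\label{eq:local}
\P(g_n>x)\sim nH(x)\quad\text{uniformly for }n^{1/(p\wedge2)+\vep}\le x\le n^K.
\end{equation}
\end{theorem}

See Section~\ref{sec:pflocal} for the proof. Note that $H$ need not be comparable with the marginal tail.

\begin{remark}
No fixed polynomial mixing rate suffices for all tail indices. Let $(Z_t)$ be iid, symmetric and regularly varying with index $\alpha>2$, and let $0<b<\alpha-1$. Take an independent stationary renewal process whose cycles exceed $k$ with probability $(1+k)^{-b-1}$. Let $\epsilon_t$ be constant on each cycle, with independent fair signs as values.

The sequence $X_t=Z_t+\epsilon_t$ is $\beta$-mixing with rate $O(m^{-b'})$ for every $b'<b$, by the usual coupling of renewal processes \cite{lin}. It satisfies {\bf(L$_S$)} with $H(x)=\P(Z>x)$. But a single long cycle gives $\P(S_n>n/2)\ge C^{-1}n^{-b}$, which is of larger order than $nH(n/2)$.
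\end{remark}

\subsection{Large deviations on the whole axis}
For $p>2$, the same condition determines the tail of $S_n$ also in the Gaussian zone and in the transition zone.

\begin{theorem}\label{thm:axis}
Assume conditions {\rm1} and {\rm2} of Theorem~\ref{thm:local} with $p>2$, as well as $\sigma^2>0$ and {\bf(L$_S$)}. Fix $a\in(1/p,1/2)$ and $K<\infty$, and let $N$ be standard normal. Then, uniformly for $x\le n^K$,
\begin{equation}\label{eq:roz}
\P(S_n>x)\sim\ov\Phi\Big(\frac x{\sigma\sqrt n}\Big)+n\,\E\big[H(x-\sigma\sqrt nN)\,\1_{x-\sigma\sqrt nN>n^a}\big].
\end{equation}
If $H$ is regularly varying with index $-\alpha$, then uniformly for $x\le n^K$,
\begin{equation}\label{eq:axis}
\P(S_n>x)\sim\ov\Phi\Big(\frac x{\sigma\sqrt n}\Big)+nH(x\vee\sqrt n).
\end{equation}
\end{theorem}

This is proved in Section~\ref{sec:pfaxis}. Conversely, \eqref{eq:axis} for all $K$ implies {\bf(L$_S$)}. The first term in \eqref{eq:axis} dominates for $x\le\sigma\sqrt{b\,n\log n}$ if $b<\alpha-2$. The second dominates for $x\ge\sigma\sqrt{b\,n\log n}$ if $b>\alpha-2$. So Nagaev's threshold persists under dependence, with the long-run variance in place of the variance.

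\subsection{Ruin probabilities}

\begin{theorem}\label{thm:ruin}
Assume conditions {\rm1} and {\rm2} of Theorem~\ref{thm:local} with $p>1$, as well as {\bf(L$_M$)} and $\limsup_{x\to\infty}H(2x)/H(x)<1/2$. Then for every $\rho>0$,
\[
\P\Big(\sup_{k\ge0}(S_k-\rho k)>x\Big)\sim\frac1\rho\int_x^\infty H(y)\,dy,\qquad x\to\infty.
\]
\end{theorem}

The proof is in Section~\ref{sec:pfruin}. If $H$ is a multiple of a regularly varying $\ov F$, this is a formula of the type obtained in \cite[Section 4.2]{mw16}. Example~\ref{ex:sv} lies outside regular variation.

\subsection{Sample path large deviations with several clusters}
A cluster need not be monotone, so we keep track of its shape. We use curves modulo parametrization, as in Whitt \cite[Chapter 15]{whitt} and Chevyrev et al. \cite{ckm}; see also Basrak et al. \cite{bps}. The distance between two continuous curves is the infimum of their uniform distance over all non-decreasing reparametrizations. Curves at distance zero are identified.

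Let $\cK$ be the separable metric space of curves $z$ in $\R^d$ that start at $0$, and let $|z|$ be the supremum norm. For a summable sequence $c$, let $[c]\in\cK$ be the polygon through its partial sums. The map $c\mapsto[c]$ is $1$-Lipschitz on $\ell^1$, and it ignores shifts and zero entries.

Let $\cP$ be the space of curves in $[0,1]\times\R^d$ that start at the origin and whose time coordinate is non-decreasing and ends at $1$. For distinct $t_1,\ldots,t_k\in[0,1]$ and $z_1,\ldots,z_k\in\cK$, let $\Gamma((t_i,z_i)_{i\le k})\in\cP$ be the curve whose space coordinate is constant, except that at time $t_i$ it runs through a translate of $z_i$. Let $\cP_k$ be the set of these curves. The set $\cP_0$ consists of the horizontal line.

\smallskip\noindent
\emph{Condition} {\bf(L)}. The tail $\ov F$ is regularly varying with index $-\alpha<0$. There are $K_0$ and a measure $\mu$ on $\cK\setminus\{0\}$, finite outside each neighborhood of $0$, such that
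\[
\frac{\E f([X_1,\ldots,X_L]/x)}{L\,\ov F(x)}\to\int f\,d\mu,\qquad L\to\infty,
\]
uniformly for $L^{K_0}\le x\le L^K$, for every $K$ and every bounded Lipschitz function $f$ that vanishes near $0$.

\smallskip
Let $\mu_k$ be $1/k!$ times the image of $(\mathrm{Leb}_{[0,1]}\otimes\mu)^{\otimes k}$ under $\Gamma$.

\begin{theorem}\label{thm:multi}
Let $(X_t)$ be a strictly stationary $\R^d$-valued sequence such that
\begin{enumerate}
\item[\rm1.] conditions {\bf(M)} and {\bf(L)} hold,
\item[\rm2.] $\E X=0$ if $\alpha>1$.
\end{enumerate}
Let $n^{1/(\alpha\wedge2)+\vep}\le x_n\le n^K$ for some $\vep>0$ and $K<\infty$, and let $\Gamma_n\in\cP$ be the polygon through the points $(j/n,S_j/x_n)$, $0\le j\le n$. Then for every $k\ge1$ and every Borel set $A\subset\cP$ at positive distance from $\cP_{k-1}$,
\[
\mu_k(A^\circ)\le\liminf_{n\to\infty}\frac{\P(\Gamma_n\in A)}{(n\ov F(x_n))^k}\le\limsup_{n\to\infty}\frac{\P(\Gamma_n\in A)}{(n\ov F(x_n))^k}\le\mu_k(\ov A)<\infty.
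\]
\end{theorem}

We prove this in Section~\ref{sec:pfmulti}.

\begin{remark}
The case $k=1$, for all such $(x_n)$, gives back the convergence in {\bf(L)} by projection on the space coordinate. So the principle of one big cluster implies the principles of all orders.

Chen et al. \cite{crz} point out that multipliers of both signs lie outside their $M_1'$ framework. Such multipliers, and matrix multipliers, are covered here. For their own model the two results are not nested, because $\cP_{k-1}$ contains all cluster shapes and not only straight jumps.
\end{remark}

\subsection{Regularly varying sequences and examples}
The local conditions follow from a drift inequality for a single moment, which may be arbitrarily small.

\begin{proposition}\label{prop:drift}
Let $(X_t)$ be regularly varying with index $\alpha$ and adapted to a filtration $(\mathcal F_t)$. Let $V_t\ge|X_t|$ be stationary and adapted. Assume that
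\begin{enumerate}
\item[\rm1.] $\P(V_0>x)=O(\ov F(x))$,
\item[\rm2.] for some $q>0$ and $\tau\in(0,1)$, all $s$ and all $t\ge1$,
\[
\E[V_{s+t}^q\mid\mathcal F_s]\le C\tau^tV_s^q+C.
\]
\end{enumerate}
Then $Q=\Theta/\|\Theta\|_\alpha$ is well defined, $\E\|Q\|_1^\alpha<\infty$, and {\bf(L)} holds with
\[
\mu=\int_0^\infty\P(y[Q]\in\cdot)\,d(-y^{-\alpha}).
\]
For $d=1$, condition {\bf(L$_g$)} holds with $H=b_g\ov F$ whenever $b_g>0$, where
\[
b_S=\E\Big(\sum_{t\in\mathbb Z}Q_t\Big)_+^\alpha,\qquad b_M=\E\Big(\sup_{k\in\mathbb Z}\sum_{t\le k}Q_t\Big)_+^\alpha.
\]
These limits are uniform over all $x\ge L^{K_0}$.
\end{proposition}

The proof is in Section~\ref{sec:pfdrift}. Theorem~\ref{thm:axis} covers $x\le n^{K_0}$ and the proposition covers $x\ge n^{K_0}$, so together they give the following.

\begin{corollary}\label{cor:all}
Assume {\bf(M)} and the conditions of Proposition~\ref{prop:drift}, with $d=1$, $\alpha>2$, $\E X=0$, $\sigma^2>0$ and $b_S>0$. Then
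\[
\sup_{x\in\R}\bigg|\frac{\P(S_n>x)}{\ov\Phi(x/(\sigma\sqrt n))+b_S\,n\ov F(x\vee\sqrt n)}-1\bigg|\to0.
\]
\end{corollary}

For $d>1$ the same statement holds for each projection $e'S_n$, $|e|=1$, with $e'\Sigma e$ and $e'Q$ in place of $\sigma^2$ and $Q$.

\begin{example}\label{ex:sre}
Let $X_t=\Psi_t(X_{t-1})$ be a causal stationary solution driven by iid random maps of $\R^d$. Assume that for some $q\in(0,1]$ and $\tau<1$,
\begin{equation}\label{eq:lip}
\E|X|^q<\infty,\qquad\E\operatorname{Lip}(\Psi_t\circ\cdots\circ\Psi_1)^q\le C\tau^t.
\end{equation}
Put $Y_t=\Psi_t\circ\cdots\circ\Psi_{t-m+1}(X_t')$, where the $X'_t$ are iid copies of $X$ independent of the maps. Then $Y_0$ has the law of $X$, $\beta_Y(m)=0$ and $\E|X_0-Y_0|^q\le C\tau^m$. This gives {\bf(M$_{\exp}$)}. Comparing the orbits of $X_0$ and of $0$ gives the drift inequality with $V_t=|X_t|$. Hence the results above apply to \emph{every} regularly varying solution, after centering if $\alpha>1$.

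Consider in particular $X_t=A_tX_{t-1}+B_t$, where $(A_t,B_t)$ has a moment of some positive order and the top Lyapunov exponent is negative. Choose $t_0$ with $\E\log\|A_{t_0}\cdots A_1\|<0$. Then \eqref{eq:lip} holds for small $q$. No positivity or minorization is needed, and it does not matter whether regular variation comes from Kesten's theorem \cite{kes} or from the noise $B_t$.
\end{example}

\begin{example}
Let $X_t=\sigma_tZ_t$ be a regularly varying GARCH process of any order; see Basrak et al. \cite{bdm} for sufficient conditions. The vector $U_t$ of current and lagged values of $X_t^2$ and $\sigma_t^2$ solves an affine recursion. Strict stationarity means that its Lyapunov exponent is negative, so Example~\ref{ex:sre} applies to $U_t$.

Since $X_t=\operatorname{sign}(Z_t)\sqrt{U_{t,1}}$, condition {\bf(M$_{\exp}$)} passes to $(X_t)$. The conditions of Proposition~\ref{prop:drift} hold with $V_t=|U_t|^{1/2}$, because $\P(\sigma_0>x)\P(|Z_0|>\vep)\le\ov F(\vep x)$. If the noise is symmetric, the non-zero entries of $Q$ have independent fair signs, so $b_M\ge b_S>0$. Thus Corollary~\ref{cor:all} holds for $\alpha>2$, with $\sigma^2=\E X^2$.
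\end{example}

\begin{example}\label{ex:sv}
Let $X_t=\sigma_tZ_t$, where $(\log\sigma_t)$ is a centered stationary Gaussian AR(1) sequence with variance $s^2>0$, and $(Z_t)$ is an independent iid standard normal sequence. This process is geometrically $\beta$-mixing. It has all moments, so it is not regularly varying.

Put $H(x)=\P(X>x)$. Then $\log H(x)\sim-(\log x)^2/(2s^2)$, which gives (H2). In the representation
\[
H(x)=\E\big[\ov\Phi((\log x-\log Z_0)/s);\,Z_0>0\big]
\]
only the range $x^{-1}\le Z_0\le x^{1/2}$ contributes asymptotically. There the argument of $\ov\Phi$ is of exact order $\log x$. This gives (H1) and $H(2x)/H(x)\to0$.

Let $\varrho<1$ bound the autocorrelations of $(\log\sigma_t)$ at non-zero lags. Let $L\le x^\gamma$ and $z=x^{1-2\gamma}$. For $i\ne j$,
\[
\P(|X_i|>z,|X_j|>z)\le2\P(|Z_0|>x^\gamma)+\exp\Big(-\frac{2(1-3\gamma)^2}{1+\varrho}\,\frac{(\log x)^2}{2s^2}\Big).
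\]
For small $\gamma$, the sum over all pairs in $[1,L]$ is $o(H(x))$. Up to this error, $\P(g_L>x)$ lies between $LH(x+Lz)$ and $LH(x-Lz)$. So {\bf(L$_S$)} and {\bf(L$_M$)} hold. Consequently \eqref{eq:roz} holds, and the ruin formula \eqref{eq:ev} is valid exactly as in the iid case.
\end{example}

\section{Proofs}\label{sec:proofs}

We use the notation of Section~\ref{sec:cluster} and write $\vartheta=\vartheta(m)\le n^{-10r}$. The integer $n$ is always large, and $\|\cdot\|$ is the total variation norm of a signed measure. If $k$ groups of coordinates of $(Y_t)$ lie in successive intervals at distance at least $m$, then their joint law is within $2(k-1)\vartheta$ of the product of the marginals.

\subsection{Conditional independence across stretches without exceedances}\label{sec:swap}

\begin{lemma}\label{lem:swap}
Let $I$ be an interval of length at most $n$. Put $U=(Y_t)_{t\in I}$, $V=(Y_t)_{t\notin I^+}$ and $G=E(I^+\setminus I)$. Then
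\[
\Big\|\P\big((U,V)\in\cdot\,,G\big)-\frac{\P(U\in\cdot\,,G)}{\P(E(I^+))}\otimes\P\big(V\in\cdot\,,E(I^+)\big)\Big\|\le n^{-5r}.
\]
\end{lemma}

\begin{proof}
The set $I^+\setminus I$ consists of two margins. Split each of them into $40r$ cells of length $m$. For a set $J$ of cells, let $B_J$ be the event that every cell in $J$ contains an exceedance. Put $\nu_J=\P((U,V)\in\cdot\,,B_J)$ and $\nu=\P((U,V)\in\cdot\,,G)$. By inclusion--exclusion,
\[
\nu\otimes\nu=\sum_{J,J'}(-1)^{|J|+|J'|}\,\nu_J\otimes\nu_{J'},
\]
a sum of $4^{80r}$ terms. We show that this measure is almost invariant under the map
\[
\iota:(U,V,U',V')\mapsto(U',V,U,V').
\]

Call a pair $(J,J')$ \emph{blocked} if $J\cup J'$ contains all cells of one margin. Then one of $J$ and $J'$ contains $10r$ pairwise non-adjacent cells. Since $m\pi\le n^{-3/4}$,
\[
\|\nu_J\otimes\nu_{J'}\|\le(m\pi)^{10r}+20r\vartheta\le n^{-7r}.
\]

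If the pair is not blocked, choose in each margin the leftmost cell that is not in $J\cup J'$. Removing these two cells divides the time axis into an inner part, which contains $I$, and an outer part. Write $J=J_{\rm in}\cup J_{\rm out}$ accordingly, and likewise for $J'$. The measure $\nu_J$ is within $6\vartheta$ of
\[
\P(U\in\cdot\,,B_{J_{\rm in}})\otimes\P(V\in\cdot\,,B_{J_{\rm out}}).
\]
Hence $\nu_J\otimes\nu_{J'}$ is within $12\vartheta\le n^{-7r}$ of a product of four measures.

Interchanging $J_{\rm in}$ and $J'_{\rm in}$ preserves $J\cup J'$, and therefore the two chosen cells. It is thus an involution of the pairs that are not blocked, and it preserves the sign $(-1)^{|J|+|J'|}$. On the products of four measures it acts in the same way as $\iota$. So the signed sum of these products is invariant under $\iota$.

It follows that $\nu\otimes\nu$ is within $2\cdot4^{80r}n^{-7r}\le n^{-5r}/2$ of its image under $\iota$. Restrict both measures to the event that $U'$ has no exceedance, and integrate out $(U',V')$. The results are
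\[
\P(E(I^+))\,\nu\qquad\text{and}\qquad\P(U\in\cdot\,,G)\otimes\P(V\in\cdot\,,E(I^+)).
\]
Finally, divide by $\P(E(I^+))\ge1/2$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{sec:pfmain}
All variables take values in Polish spaces. We join successive couplings by conditional independence given the variable that they share.

\smallskip\noindent\emph{Step 1: there are few exceedances.}
Cut $T$ into at most $4n/m$ consecutive cells, all but the last of length $m$. If $r$ cells contain an exceedance, then at least $r/2$ of them have the same parity. This event has probability at most $2(4n\pi)^{r/2}+Cn\vartheta$, which is negligible.

Group the exceedances in $T$ into maximal runs without $R$ consecutive non-exceedances. Outside the event just considered there are fewer than $r$ runs, each of length at most $r(R+m)\le D$. So they occupy an admissible family of intervals.

\smallskip\noindent\emph{Step 2: separating the clusters from the small values.}
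For an admissible family $\cI=(I_1,\ldots,I_k)$, let $A_\cI$ be the event that $(\un Y_t)_{t\in I_i}$ is a cluster for each $i$ and that $T^+$ contains no other exceedance. These events are disjoint subsets of $A=E(T^+\setminus T)$. By Step 1 they cover $A$ up to a negligible event. Put $O_\cI=T^+\setminus\bigcup_iI_i^+$.

Apply Lemma~\ref{lem:swap} to $I_1$. The other intervals and $O_\cI$ do not meet $I_1^+$, so their coordinates are part of $V$. By \eqref{eq:Pi}, the lemma splits off a factor $\Pi$ and replaces $A_\cI$ by $A_{(I_2,\ldots,I_k)}$. Repeat this for $I_2,\ldots,I_k$. Write $\Pi_\ell$ for the restriction of $\Pi$ to length $\ell$; it has mass at most one. We obtain
\begin{multline*}
\Big\|\P\Big(\big((\un Y_t)_{I_1},\ldots,(\un Y_t)_{I_k},(Y_t)_{O_\cI}\big)\in\cdot\,,A_\cI\Big)\\
-\Pi_{|I_1|}\otimes\cdots\otimes\Pi_{|I_k|}\otimes\P\big((Y_t)_{O_\cI}\in\cdot\,,E(T^+)\big)\Big\|\le rn^{-5r}.
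\end{multline*}
There are at most $(r+1)(4n)^{2r}\le n^{3r}$ admissible families, so the sum of these errors is negligible.

Let $Y^0$ have the law of $Y$ given $E(T^+)$, and let $\xi$ be independent of $Y^0$. Summing over $\cI$ gives two measures on the triples formed by the family, its clusters and the values on $O_\cI$. By \eqref{eq:gibbs}, the second measure is a multiple of the law of the triple formed from $\xi$ and $Y^0$. The first has mass $\P(A)\ge1/2$, up to a negligible term.

After normalizing, we can therefore couple $(\xi,Y^0)$ with a sequence $Y'$ that has the law of $Y$ given $A$, in such a way that outside a negligible event
\[
\un Y'_t=\xi_t\quad(t\in T),\qquad Y'_t=Y^0_t\quad(t\in O_\cI).
\]
Here $\cI$ is the family occupied by $\xi$.

The event $A$ depends only on times at distance more than $m$ from $[1,n]$. So the laws of $Y$ and $Y'$ on $[1,n]$ differ by $O(\vartheta)$, and we may assume that $Y=Y'$ on $[1,n]$ outside a negligible event. By {\bf(M)}, also $\sum_{t=1}^n|X_t-Y_t|\le1$ outside a negligible event. This proves the second bound in \eqref{eq:main}.

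The set $\bigcup_iI_i^+$ has at most $3rD$ elements, and on it $|Y_t'-\xi_t-Y^0_t|\le2u$. Therefore, outside a negligible event,
\begin{equation}\label{eq:split}
\max_{k\le n}\Big|S_k-\sum_{t=1}^k\xi_t-\sum_{t=1}^kY^0_t\Big|\le1+6rDu=o(n^{2\eta}u).
\end{equation}
It remains to approximate the partial sums of $Y^0$. We construct $W$ from $Y^0$ and independent randomness, so it will be independent of $\xi$.

\smallskip\noindent\emph{Step 3: concentration, and the case $p\le2$.}
Put $\ov Y_t=Y_t-\un Y_t$ and $s^2=\E|\ov Y_0|^2$. We claim that, uniformly in $B\subset[1,n]$,
\begin{equation}\label{eq:conc}
\P\Big(\Big|\sum_{t\in B}Y_t^0\Big|>n^\eta\big(s\sqrt{|B|}+u\big)\Big)\quad\text{is negligible.}
\end{equation}
Since $\P(E(T^+))\ge1/2$, it suffices to prove this for $\ov Y$ in place of $Y^0$. We have $n|\E\ov Y_0|\le Cnu^{1-p}\le Cu$; for $p>1$ this uses $\E X=0$.

Split $B$ into its $m$ residue classes modulo $m$. Within a class the variables are independent up to an error $2n\vartheta$. For independent variables, Bernstein's inequality shows that a coordinate of the centered sum exceeds $n^{\eta/2}(s\sqrt{|B|}+u)$ in absolute value with probability at most $2\exp(-n^{\eta/2}/4)$. Since $m=o(n^{\eta/2})$, the claim follows.

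If $p\le2$, then $ns^2\le Cnu^{2-p}\le Cu^2$. Now \eqref{eq:split} and \eqref{eq:conc}, applied to all sets $B=[1,k]$, prove the theorem in this case.

\smallskip\noindent\emph{Step 4: the case $p>2$.}
Now $s$ is bounded and $1/p+12\eta<1/2$. Put $\ell=\lceil n^{5\eta}\rceil$. Divide time into periods consisting of a gap of length $R$ followed by a block of length $\ell$.

Apply Lemma~\ref{lem:swap} to the blocks in $[1,n]$, one after another, each time restricting both measures to $E(T^+)$. This shows that, up to a negligible error in total variation, the block sums of $Y^0$ are iid. Their common law is that of a variable $\zeta$, distributed as $Y_1+\cdots+Y_\ell$ given $E([1,\ell]^+)$.

We have $|\zeta|\le\ell u$, and the conditioning removes an event of probability at most $3\ell\pi$. By H\"older's inequality and \eqref{eq:cov},
\begin{align*}
|\E\zeta|&\le C\ell(\ell\pi)^{1-1/p},\\
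\cov(\zeta)&=\cov(S_\ell)+O\big(\ell^2(\ell\pi)^{1-2/p}+\ell^2\vartheta^{1/2-1/p}\big)=\ell\,\Sigma+O(1).
\end{align*}
The means of all blocks together therefore contribute at most $C\ell n^{1/p}\le C\ell u$.

Combine the periods into groups of $b=\lfloor n^{1-4\eta}/(\ell+R)\rfloor$. A group has duration $w=b(\ell+R)\le n^{1-4\eta}$, and there are at most $2n^{4\eta}$ complete groups in $[1,n]$.

We use Zaitsev's inequality \cite[Theorem 1.1]{zai}, combined with Strassen's theorem, in the following form. Consider a sum of independent centered vectors in $\R^d$, each bounded by $v$, and let $y>0$. The sum can be coupled with a centered Gaussian vector of the same covariance, so that their distance exceeds $y$ with probability at most $C_d\exp(-y/(C_dv))$.

Apply this to each group separately, with $v=2\ell u$ and $y=n^\eta v$. We obtain iid standard normal vectors $N_j$ such that $(b\cov(\zeta))^{1/2}N_j$ approximates the centered sum of the blocks in the $j$th group. Outside a negligible event, the total error is $O(n^{10\eta}u)=O(n^{1/2-\eta})$.

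Let $W$ be a Brownian motion with covariance $\Sigma$ and increments
\[
W_{jw}-W_{(j-1)w}=(w\Sigma)^{1/2}N_j.
\]
For positive semidefinite matrices, $\|A^{1/2}-B^{1/2}\|\le\|A-B\|^{1/2}$ in operator norm. Moreover, $b\cov(\zeta)-w\Sigma=O(bR)$. Hence the partial sums of the differences between the two Gaussian sequences have covariance $O(nR/\ell)=O(n^{1-4\eta})$. Outside a negligible event they are at most $n^{1/2-\eta}$.

The gaps contain at most $n^{1-4\eta}$ times. By \eqref{eq:conc}, they contribute $O(n^{1/2-\eta})$ up to each time $jw$. The same bound holds for the oscillation of the partial sums of $Y^0$ between consecutive multiples of $w$, again by \eqref{eq:conc}. It also holds for the oscillation of $W$, by the reflection principle. Together with \eqref{eq:split}, the total error is $O(n^{1/2-\eta})\le h$ outside a negligible event.\qed

\subsection{Proof of Theorem~\ref{thm:local}}\label{sec:pflocal}
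Clearly \eqref{eq:local} implies {\bf(L$_g$)}. Now assume {\bf(L$_g$)}. Take $L=\lceil x^{1/K}\rceil$ with $K$ large, and use $\P(g_L>x)\le L\ov F(x/L)$. This gives, for every $\vep>0$,
\begin{equation}\label{eq:Hupper}
H(x)\le x^{-p(1-\vep)}\qquad\text{for large }x.
\end{equation}
By condition 2, negligible terms are $o(H(n^K))$ for every $K$.

For a word $c$, let $g(c)$ be its sum or its largest partial sum, the empty sum included. Both functionals are subadditive under concatenation and ignore zeros. Put $G(y)=\Pi\{g(c)>y\}$.

For $D\le L\le n$ and $y>0$, let $\Lambda_L(y)$ be the total intensity of the pairs $(t,c)$ whose part inside $[1,L]$ has $g>y$. A cluster that is cut by an endpoint of $[1,L]$ meets this interval only within its first or its last $D$ times. Hence
\begin{equation}\label{eq:Lambda}
(L-D)G(y)\le\Lambda_L(y)\le LG(y)+2\Lambda_D(y).
\end{equation}
Write $g_L^\xi=g(\xi_1,\ldots,\xi_L)$. For $0<rz<y$ we have
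\begin{equation}\label{eq:onebig}
\cZ^{-1}\Lambda_L(y)\le\P(g^\xi_L>y)\le\Lambda_L(y-rz)+\Lambda_L(z)^2.
\end{equation}
The lower bound counts the configurations with a single cluster. For the upper bound, recall that there are at most $r$ clusters. So on the event $g_L^\xi>y$, either two parts have $g>z$, or one part has $g>y-rz$.

\begin{lemma}\label{lem:G}
Let $1/p<a<K$. There are $\theta,\kappa>0$ such that the following holds for all sufficiently small $\eta$. Uniformly for $n^a\le y\le n^K$ and $D\le L\le n$, with $z=y^{1-\theta}$,
\begin{gather*}
G(y)\sim H(y),\qquad\Lambda_D(y)=O(DH(y)),\qquad\P(g_n^\xi>y)\sim nH(y),\\
\Lambda_L(z)^2=O(n^{-\kappa}LH(y)),\qquad rz\le y^{1-\theta/2}.
\end{gather*}
\end{lemma}

\begin{proof}
Choose $a'\in(1/p,a)$, and $\vep>0$ with $\kappa:=ap(1-3\vep)-1>0$. Choose $\theta$ as in (H2) for this $\vep$, and so small that $a(1-\theta)>a'$. Let $\eta<1/2$ satisfy
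\[
1/p+4\eta<a',\qquad2\eta K_0<a',\qquad\eta<a\theta.
\]
Then $rz\le y^{1-\theta/2}$.

For $L\in\{D,D^2\}$, the second bound in \eqref{eq:main} gives
\[
|g_L-g_L^\xi|\le L(u+1)\le2n^{a'-\eta}
\]
outside a negligible event. By {\bf(L$_g$)} and (H1),
\begin{equation}\label{eq:short}
\P(g_L^\xi>y)\sim LH(y)\qquad\text{uniformly for }n^{a'}\le y\le n^{K+1}.
\end{equation}
In this range, the lower bounds in \eqref{eq:onebig} and \eqref{eq:Lambda} give $\Lambda_D(y)=O(DH(y))$ and $G(y)\le(1+o(1))H(y)$. By \eqref{eq:Lambda} we then have $\Lambda_L(y)=O(LH(y))$ for all $L\in[D,n]$.

Now let $n^a\le y\le n^K$, so that $z\ge n^{a'}$. By (H2) and \eqref{eq:Hupper},
\[
\Lambda_L(z)^2\le CL^2H(y)^{2-2\vep}\le Cn^{-\kappa}LH(y).
\]
Apply \eqref{eq:short}, \eqref{eq:onebig} and \eqref{eq:Lambda} with $L=D^2$ at the level $y+rz$. This gives
\[
(1+o(1))D^2H(y)\le D^2G(y)+o(D^2H(y)),
\]
so $G(y)\sim H(y)$. The claim about $g^\xi_n$ now follows from \eqref{eq:Lambda} and \eqref{eq:onebig} with $L=n$.
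\end{proof}

To prove \eqref{eq:local}, replace $p$ by $p\wedge2$. Apply the lemma with $a=1/p+\vep/2$, with $K+1$ in place of $K$, and with $3\eta<\vep/2$. By Theorem~\ref{thm:main}, up to negligible terms $\P(g_n>x)$ lies between $\P(g^\xi_n>x+h)$ and $\P(g_n^\xi>x-h)$. By the lemma and (H1), both are asymptotic to $nH(x)$.\qed

\subsection{Proof of Theorem~\ref{thm:axis}}\label{sec:pfaxis}
We may assume $K\ge1$. Take $\eta$ small, and put $s=\sigma\sqrt n$, $z=x/s$ and $J=\xi_1+\cdots+\xi_n$. The right-hand side of \eqref{eq:roz} is at least $C^{-1}H(n^{K+1})$, so negligible terms can be ignored.

By Corollary~\ref{cor:free}, $\P(S_n>x)\sim\P(J>x-sN)$, with $N$ independent of $J$. Condition on $y=x-sN$ and distinguish four cases.
\begin{itemize}
\item If $y<0$, then $\cZ^{-1}\le\P(J>y)\le1$. This case contributes $(1+o(1))\ov\Phi(z)$.
\item The case $0\le y\le n^a$ has probability $\ov\Phi(z-n^a/s)-\ov\Phi(z)$. Since $a<1/2$, this is $o(\ov\Phi(z))$ plus a negligible term, as in the proof of Corollary~\ref{cor:free}.
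\item If $n^a<y\le n^{K+1}$, then $\P(J>y)\sim nH(y)$ by Lemma~\ref{lem:G}.
\item The case $y>n^{K+1}$ has negligible probability.
\end{itemize}
This proves \eqref{eq:roz}.

Now let $H$ be regularly varying. By \eqref{eq:Hupper}, $nH(n^a)\le n^{-\kappa}$ for some $\kappa>0$. If $z\le(\log n)^{1/4}$, then $\ov\Phi(z)=n^{-o(1)}$, and the Gaussian term dominates in both \eqref{eq:roz} and \eqref{eq:axis}.

Suppose that $z>(\log n)^{1/4}$. Choose $A$ with $n^{-A/8}=o(H(n^K))$, and then $0<\theta<\min(1/2,\kappa/A)$. Split the second term in \eqref{eq:roz} according to whether $y>\theta x$ or not. The first part is asymptotic to $nH(x)$, by regular variation and bounded convergence.

The second part is at most $n^{-\kappa}\ov\Phi((1-\theta)z)$. If $z^2\le A\log n$, this is at most $Cn^{\theta A-\kappa}\ov\Phi(z)=o(\ov\Phi(z))$. Otherwise it is at most $n^{-A/8}=o(H(x))$. This proves \eqref{eq:axis}.\qed

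\subsection{Proof of Theorem~\ref{thm:ruin}}\label{sec:pfruin}
We may assume $1<p\le2$. Put $\ov H(x)=\int_x^\infty H(y)\,dy$. By (H1),
\begin{equation}\label{eq:Hbar}
x^{1-\vep}H(x)=o(\ov H(x))\qquad\text{for every }\vep>0.
\end{equation}
The assumption on $H(2x)/H(x)$ gives $\limsup\ov H(2x)/\ov H(x)<1$.

Fix a large constant $B$ and let $n=\lfloor Bx\rfloor$. By Theorem~\ref{thm:local}, the probability that $S_k-\rho k>x$ for some $k>n$ is at most
\begin{equation}\label{eq:late}
\sum_{j\ge0}\P(M_{2^{j+1}n}>\rho2^jn)\le2\sum_{j\ge0}2^{j+1}nH(\rho2^jn)\le C\,\ov H(\rho n/2),
\end{equation}
where $C$ does not depend on $B$.

For the times up to $n$ we use Theorem~\ref{thm:main} and Lemma~\ref{lem:G}, with $g=M$, $1/p<a<1$, $K=2$, $z=x^{1-\theta}$ and small $\eta$.

Suppose that $\xi$ consists of a single cluster $c$, placed at $t\in[1,n-D]$, with $g(c)>x+\rho(t+D)+h$. If \eqref{eq:main} holds, then ruin occurs. So the probability of ruin by time $n$ is at least
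\[
\cZ^{-1}\sum_{t=1}^{n-D}G\big(x+\rho(t+D)+h\big)-o(\ov H(x)).
\]

Conversely, suppose that ruin occurs at a time $k\le n$, that \eqref{eq:main} holds, and that at most one part of a cluster inside $[1,n]$ has $g>z$. Then some cluster meeting $[1,k]$ has a part with $g>x+\rho k-h-rz$. Either this cluster starts at some $t\in[1,k]$, or it is cut by the left endpoint. The probability of ruin by time $n$ is therefore at most
\[
\sum_{t=1}^nG(x+\rho t-h-rz)+\Lambda_D(x-h-rz)+\Lambda_n(z)^2+o(\ov H(x)).
\]
By Lemma~\ref{lem:G}, (H1) and \eqref{eq:Hbar}, both bounds equal
\[
\rho^{-1}\big(\ov H(x)-\ov H(x+\rho n)\big)+o(\ov H(x)).
\]
Combine this with \eqref{eq:late}. Let $x\to\infty$ and then $B\to\infty$.\qed

\subsection{Proof of Theorem~\ref{thm:multi}}\label{sec:pfmulti}
Choose $p\le2$ with $p<\alpha$ and $1/p<1/(\alpha\wedge2)+\vep/2$. We apply Theorem~\ref{thm:main} with $\eta$ sufficiently small in terms of $\alpha$, $\vep$, $k$ and $K_0$. Write $x=x_n$ and $q_n=n\ov F(x)$. Then $q_n$ lies between two negative powers of $n$, so negligible events can be ignored.

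Call a cluster \emph{big} if $\|c\|_1>x/D^2$. The other clusters of $\xi$ have total $\ell^1$-norm at most $rx/D^2=o(x)$. By \eqref{eq:crude} and Potter's bounds,
\begin{equation}\label{eq:big}
\Pi\{c\text{ is big}\}\le D^\nu\,\ov F(x),\qquad\nu=\lceil3\alpha\rceil+2.
\end{equation}
Consider an admissible family of big clusters, all meeting a given interval. By \eqref{eq:gibbs}, the probability that these are exactly the big clusters meeting that interval lies between $\cZ^{-1}$ and $1$ times their product intensity.

\smallskip\noindent\emph{Step 1: one cluster.}
Let $f\ge0$ be as in {\bf(L)}. We claim that
\begin{equation}\label{eq:Pilimit}
\frac1{\ov F(x)}\int f([c]/x)\,\Pi(dc)\to\int f\,d\mu.
\end{equation}
Take $L=D^{\nu+2}$. For small $\eta$ we have $L\le n$, $L^{K_0}\le x$ and $Lu=o(x)$.

By \eqref{eq:main}, the curve $[X_1,\ldots,X_L]/x$ is within $o(1)$ of the curve formed by the parts of the big clusters inside $[1,L]$, divided by $x$. The two values of $f$ thus differ by $o(1)$. Both vanish unless the first curve has norm above a fixed positive constant, and by {\bf(L)} this has probability $O(L\ov F(x))$.

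By \eqref{eq:big}, two big clusters meet $[1,L]$ with probability at most $(2LD^\nu\ov F(x))^2$. A big cluster is cut by an endpoint with probability at most $2D^{\nu+1}\ov F(x)$. Both quantities are $o(L\ov F(x))$. A single cluster has between $L-D$ and $L$ positions inside $[1,L]$, and $f([c]/x)\ne0$ implies that $c$ is big. Hence
\[
\E f([X_1,\ldots,X_L]/x)=(1+o(1))\,L\int f([c]/x)\,\Pi(dc)+o(L\ov F(x)).
\]
Together with {\bf(L)}, this proves \eqref{eq:Pilimit}.

\smallskip\noindent\emph{Step 2: $k$ clusters.}
Let $\phi\ge0$ be a bounded Lipschitz function on $\cP$ that vanishes within distance $2\delta$ of $\cP_{k-1}$. It suffices to show that
\begin{equation}\label{eq:testfn}
q_n^{-k}\,\E\phi(\Gamma_n)\to\int\phi\,d\mu_k<\infty.
\end{equation}
Indeed, the theorem then follows by approximating the indicators of $A^\circ$ and $\ov A$.

Consider the big clusters that meet $[1,n]$. Let $\Gamma_n^*$ be the curve that runs through their parts inside $[1,n]$, divided by $x$, at the times $(t_i\vee1)/n$, where $t_i$ are their starting times. By \eqref{eq:main}, the distance between $\Gamma_n$ and $\Gamma_n^*$ is at most
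\[
h/x+r/D^2+(D+1)/n=o(1).
\]

More than $k$ big clusters meet $[1,n]$ with probability at most $(2D^\nu q_n)^{k+1}$. This is $o(q_n^k)$ for small $\eta$. Suppose that there are at most $k$. Deleting an excursion $z_i$ moves a curve by at most $|z_i|$. So $\phi(\Gamma_n)$ and $\phi(\Gamma_n^*)$ both vanish unless there are exactly $k$ excursions, each of norm at least $\delta$.

By \eqref{eq:Pilimit}, the clusters inside $[1,n]$ that give such an excursion have intensity $O(q_n)$. The big clusters cut by an endpoint have intensity at most $2D^{\nu+1}\ov F(x)=o(q_n)$. It follows that
\[
\E\phi(\Gamma_n)=\frac1{k!}\sum_{t_1,\ldots,t_k}\int\phi\Big(\Gamma\big((t_i/n,[c^{(i)}]/x)_{i\le k}\big)\Big)\prod_{i=1}^k\Pi(dc^{(i)})+o(q_n^k),
\]
where the sum runs over distinct times in $[1,n]$. Here we have added the tuples in which two times are within $2D$ of each other, or one time is within $D$ of $n$. Their contribution is $O(q_n^kD/n)$.

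Choose $\delta'<\delta$ with $\mu\{|z|=\delta'\}=0$. By \eqref{eq:Pilimit}, the measures $\Pi\{[c]/x\in\cdot\}/\ov F(x)$, restricted to $\{|z|>\delta'\}$, converge weakly to the restriction of $\mu$. Since $\cK$ is separable, their products converge as well. The integrand is bounded, vanishes if some $|z_i|\le\delta$, and is continuous wherever the times are distinct. This proves \eqref{eq:testfn}.\qed

\subsection{Proof of Proposition~\ref{prop:drift}}\label{sec:pfdrift}
We use Theorem 2.1 and Proposition 3.1 of Buritic\'a et al. \cite{bmw} for the $\ell^1$-norm, in the following form. Let $(X_t)$ be regularly varying, with $\|\Theta\|_1+\|\Theta\|_\alpha<\infty$ a.s. Let $x=x_L$ satisfy $L\ov F(x)\to0$ and $L/\sqrt x\to0$. Assume that for every $\delta>0$,
\begin{gather}
\lim_{k\to\infty}\limsup_{L\to\infty}\P\Big(\max_{k\le t\le L}|X_t|>\delta x\Bigm||X_0|>\delta x\Big)=0,\label{eq:AC}\\
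\lim_{\vep\downarrow0}\limsup_{L\to\infty}\frac{\P\big(\sum_{t=1}^L|X_t|\1_{|X_t|\le\vep x}>\delta x\big)}{L\ov F(x)}=0.\label{eq:CS}
\end{gather}
Then
\[
\frac{\P(\sum_{t=1}^L|X_t|>x)}{L\ov F(x)}\to\E\|Q\|_1^\alpha.
\]
If this limit is finite, then
\[
\frac{\P(x^{-1}(X_1,\ldots,X_L)\in\cdot)}{L\ov F(x)}\to\int_0^\infty\P(yQ\in\cdot)\,d(-y^{-\alpha})
\]
on $\ell^1$ modulo shifts, for bounded continuous test functions that vanish near $0$.

By Jensen's inequality we may assume $q<\alpha$. Put $K_0=2+1/q$ and take any $x_L\ge L^{K_0}$. The two growth conditions then hold.

By Karamata's theorem, $\E[V_0^q;|X_0|>y]\le Cy^q\ov F(y)$ for large $y$. The drift inequality therefore gives
\[
\P(|X_0|>y,|X_t|>y')\le C\ov F(y)\big(\tau^t(y/y')^q+y'^{-q}\big),\qquad t\ge1.
\]
Summing over $t$, with $y=y'=\delta x$, proves \eqref{eq:AC}. Taking $(y,y')=(x,\vep x)$ and $(y,y')=(\vep x,x)$, with $\vep=\tau^{t/(2\alpha)}$, and letting $x\to\infty$, we get
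\[
\P\big(P_\alpha|\Theta_{\pm t}|>\tau^{t/(2\alpha)}\big)\le C\tau^{t/2}.
\]
By the Borel--Cantelli lemma, $\Theta$ decays exponentially a.s.

Next, let $w\ge L^{1/q}$ and $N_w=\#\{t\in[1,L]:w<V_t\le2w\}$. On the event $V_s\le2w$,
\[
\sum_{t=s}^L\P(V_t>w\mid\mathcal F_s)\le1+C\sum_{t\ge1}\tau^t+CLw^{-q}\le C.
\]
Fix an integer $j>\alpha$. Expand $N_w^j$ as a sum over ordered times and condition successively. This gives $\E N_w^j\le CL\ov F(w)$.

Put $w_i=2^i\vep x$ for $i\in\mathbb Z$. By Minkowski's inequality and Potter's bounds,
\begin{align*}
\Big\|\sum_{t=1}^L(V_t\wedge\vep x)\1_{V_t>2L^{1/q}}\Big\|_j&\le C\sum_{i:\,w_i\ge L^{1/q}}(2w_i\wedge\vep x)\big(L\ov F(w_i)\big)^{1/j}\\
&\le C\vep x\big(L\ov F(\vep x)\big)^{1/j},
\end{align*}
where $C$ does not depend on $\vep$. The terms with $V_t\le2L^{1/q}$ add up to at most $2L^{1+1/q}=o(x)$.

By Markov's inequality, the upper limit in \eqref{eq:CS} is at most $C\delta^{-j}\vep^{j-\alpha}$. This proves \eqref{eq:CS}. With $\vep=\delta=1$ it also shows that $\P(\sum_{t\le L}|X_t|>x)=O(L\ov F(x))$, so $\E\|Q\|_1^\alpha<\infty$.

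Condition {\bf(L)} follows by applying the map $c\mapsto[c]$. The convergence is uniform because the sequence $(x_L)$ was arbitrary. Finally, the endpoint and the maximum of a curve are continuous and positively homogeneous functionals. Since $\mu$ is homogeneous, their level sets at height one are $\mu$-null. This gives {\bf(L$_S$)} and {\bf(L$_M$)}.\qed

\end{document}
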